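\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Hel}{\mathcal H_{\rm el}}
\newcommand{\Had}{H_{\rm ad}}
\newcommand{\Hsc}{H_{\rm sc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent{\bf Proof}\quad}
\newcommand{\ep}{\hfill\rule{7pt}{9pt}\medskip}

\begin{document}

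\title{Tunneling Splittings in Hydrogen Bonds and Other Molecules:\\
A Born--Oppenheimer Theory with Small Relative Error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When a molecule has several equivalent equilibrium shapes, its lowest
level splits by an exponentially small amount. The Born--Oppenheimer
approximation misplaces each level by vastly more than this. We prove
that it nevertheless gives the splitting with a small \emph{relative}
error.

Our basic inequality holds for arbitrary ratios of the nuclear masses
and requires no information about the tunneling paths. For the full
Coulomb Hamiltonian with nuclear masses of order $h^{-2}$, the error of
the adiabatic approximation is $O(h)$ times the Born--Oppenheimer
splitting. In the absence of a geometric phase, the true and
Born--Oppenheimer splittings have ratio $1+O(h^{1/2})$. Nuclear
collisions and conical intersections are allowed, since we show that
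the optimal tunneling paths avoid them.
\end{abstract}

\section{Introduction}

Hagedorn and Joye \cite{HJ1,HJ2} computed the vibrational levels of
hydrogen bonded molecules as expansions in powers of a small
parameter. This article concerns an effect that no such expansion can
detect. If the hydrogen nucleus in $A\,H\,A$ has two equivalent
equilibrium positions with a high barrier between them, the lowest
level splits in two. The inversion of ammonia and the rearrangements
of water clusters are other examples. With electron mass $1$ and
nuclear masses of order $h^{-2}$, the splitting should be roughly
$e^{-S/h}$, where $S$ is the action of the best tunneling path.

In practice, such splittings are calculated from a Schr\"odinger
operator for the nuclei alone, whose potential is the ground state
electron energy. This makes an error of order $h^2$ in each level,
which is far larger than the quantity being calculated. Moreover, the
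usual lower bounds for splittings rely on a positive ground state, and
a molecule with fermionic electrons does not have one. Our purpose is
to justify the calculation from the Coulomb Hamiltonian. We obtain
three results.
\begin{enumerate}
\item Confine the nuclei to a region in which the electronic ground
state is isolated, and let $h^{-2}$ be the smallest nuclear mass.
Suppose the adiabatic nuclear operator has a symmetric tunneling
doublet with splitting $\Delta$, zero point energy $e_1$, and gap
$\lambda$ to the next level. If there is no geometric phase, the true
splitting satisfies
\[
\left|\frac{E_2-E_1}{\Delta}-1\right|\ \le\
C\,h^2\ \frac{e_1+\lambda+h^2}{\lambda}\ \log\frac{\lambda}{\Delta}
\]
whenever $\Delta/\lambda$ and the right side are small. The constant
depends only on the electronic gap and on two derivatives of the
electronic eigenvector. A similar bound holds for any number of wells,
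and with geometric phases (Theorem \ref{main}).
\item For an unconfined Coulomb molecule with non--degenerate
equivalent wells, the level spacings in the lowest multiplet are those
of the adiabatic operator, up to $O(h)$ times the Born--Oppenheimer
width. Without a geometric phase, the true width is asymptotic to the
Born--Oppenheimer width, and so equals $e^{-(S+o(1))/h}$
(Theorem \ref{coulomb}). The optimal paths may be degenerate, and
there may be infinitely many of them.
\item An optimal tunneling path never meets a nuclear collision or a
conical intersection (Proposition \ref{paths}). If all crossings of
the ground state are conical, the electronic gap that we need is
therefore automatic.
\end{enumerate}

The proof rests on two ideas. The first is to multiply the
non--adiabatic coupling by a complex number $z$. The tunneling matrix
is an even analytic function of $z$. An \emph{upper} bound for it on a
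disc of radius about $h^{-1/2}$ then shows, by Cauchy's estimates,
that its values at $z=0$ and $z=1$ nearly agree. This replaces
positivity, provided the upper bound is sharp up to a constant factor.
The second idea supplies such a bound. We use a weight built from an
obstacle problem for the nuclear ground state, instead of one built
from the Agmon distance. No WKB approximation is constructed.

For scalar Schr\"odinger operators, the theory of splittings goes back
to Simon \cite{Si2} and to Helffer and Sj\"ostrand \cite{HS}; see
\cite{Sh} for recent work. The result closest to ours is that of
Martinez \cite{Ma}, who treated Born--Oppenheimer tunneling for smooth
interactions and point wells by WKB methods. For Coulomb molecules,
Klein, Martinez, Seiler, and Wang \cite{KMSW} expanded the levels to
all orders, and Martinez and Sordoni \cite{MS} constructed effective
Hamiltonians with $O(h^\infty)$ errors; \cite{Je} is a survey. Such
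errors exceed the splitting. Errors of size $e^{-c/h}$ are known for
analytic interactions \cite{HJ3}, but there $c$ is unrelated to $S$.
We know of no earlier lower bound for a nuclear tunneling splitting of
the full Coulomb Hamiltonian.

\medskip\noindent{\bf Remarks}
\begin{enumerate}
\item Several tools are borrowed. Equilibrium potentials are used to
study small eigenvalues of diffusions in \cite{BGK}, and weights made
from positive solutions appear in \cite{DFP}. Our exclusion of
collisions is Marchal's averaging argument from celestial mechanics
\cite{Mar}. Section \ref{loc} follows the pattern of \cite{HS}.
\item We treat only the lowest multiplet with zero angular momentum.
If geometric phases make different paths cancel, our error term may
exceed the splitting, and we then obtain only an upper bound.
\end{enumerate}

Section \ref{model} sets up the Hamiltonian and states the inequality
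for confined molecules. Section \ref{expansion} proves it. Section
\ref{free} removes the confinement.

\section{The Molecular Hamiltonian and its Adiabatic Approximation}
\label{model}

The nuclei have masses $M_\mu$, charges $Z_\mu$, and positions
$x_\mu\in\mathbb R^3$. We set $h^{-2}=\min M_\mu$. In the nuclear
center of mass frame, the configuration space is
$X=\{x:\sum M_\mu x_\mu=0\}$. The nuclear kinetic energy is
\[
T\ =\ -D^2\ =\ -\sum_j D_j^2,
\]
where the $\sqrt2\,D_j$ are the derivatives along a basis of $X$ that
is orthonormal for $\sum M_\mu|x_\mu|^2$. With electron positions
$y_l$, the clamped nuclei Hamiltonian is, up to an additive constant,
\[
H_e^0(x)=\sum_l\Big(-\frac12\nabla_l^2-\sum_\mu\frac{Z_\mu}{|y_l-x_\mu|}\Big)
+\sum_{l<l'}\frac1{|y_l-y_{l'}|}
+\sum_{\mu<\nu}\frac{Z_\mu Z_\nu}{|x_\mu-x_\nu|}.
\]
It acts on the space $\Hel$ of antisymmetric wave functions with a
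fixed total spin and maximal spin component. The molecular
Hamiltonian, with the total center of mass removed, is
\[
H\ =\ T+H_e(x),\qquad
H_e(x)\ =\ H_e^0(x)-\frac1{2\sum M_\mu}\Big(\sum_l\nabla_l\Big)^2 .
\]
It commutes with the group $\cG$ generated by spatial rotations,
inversion, and permutations of identical nuclei. \emph{Throughout, all
operators are restricted to rotation invariant wave functions.} Our
constructions commute with $\cG$, so nuclear statistics can be imposed
afterwards.

In this section and the next, $H_e(x)$ may be any real,
$\cG$--covariant family that satisfies the following hypotheses.

\medskip\noindent{\bf H1.}\quad
The set $\cO\subset X$ is bounded, open, and $\cG$--invariant, and
$\cG$ permutes its components transitively. For $x\in\cO$, the bottom
$V_e(x)$ of the spectrum of $H_e(x)$ is a simple eigenvalue, and the
rest of the spectrum is at least $V_e(x)+2\gamma$. Locally there is a
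real normalized $C^2$ eigenvector $\chi(x)$, with
$\|D\chi\|\le C_0h$ and $\|D^2\chi\|\le C_0h^2$.

\medskip
Let $H_\cO$ be $H$ with Dirichlet conditions outside $\cO$, defined by
its quadratic form. We decompose wave functions as
\[
\Psi(x)\ =\ f(x)\,\chi(x)+\Psi_\perp(x),\qquad \Psi_\perp(x)\perp\chi(x).
\]
Since $\chi$ is determined only up to sign, $f$ is a section of a flat
line bundle. Its holonomy is the geometric phase of \cite{MT}.

\medskip\noindent{\bf H2.}\quad
The nuclear potential $U$ is a bounded $\cG$--invariant function on
$\cO$, with $0\le U\le V_e+\gamma$.

\medskip
We put $r=V_e+\|D\chi\|^2-U$. The choice $r=0$ is the adiabatic, or
Born--Huang, approximation. Let $\Had$ be $T+U$ acting on sections
$f$, and let $\Hsc$ be $T+U$ acting on scalar functions, both with
Dirichlet conditions. Denote their eigenvalues by $a_1\le a_2\le\cdots$
and $e_1\le e_2\le\cdots$. The diamagnetic inequality gives
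$a_1\ge e_1$. If $\chi$ can be chosen continuously on all of $\cO$, it
is rotation invariant because $SO(3)$ is connected, and the two
operators coincide. In any case, $\Hsc$ has a positive,
$\cG$--invariant, normalized ground state $\phi$.

Fix $k\ge2$ and $0<\lambda\le\gamma$. Let $\cR_{\rm ad}$ and
$\cR_{\rm sc}$ be the spans of the first $k$ eigenvectors of the two
operators, and define
\begin{gather*}
\Delta=e_k-e_1,\qquad L=\log(\lambda/\Delta),\qquad
\cE=e_1+\lambda+h^2,\\
\beta=\sup_\cO\frac{|r|}{U+\cE},\qquad\qquad
\eta=(h^2+\beta)\,\frac{\cE}{\lambda}\,L .
\end{gather*}
The last hypothesis involves a small number $\delta$. It says that the
first $k$ levels form a tunneling multiplet.

\medskip\noindent{\bf H3.}\quad
We have $0<\Delta\le\delta\lambda$, \ $a_k\le e_1+\lambda/L$, and
$e_{k+1},\,a_{k+1}\ge e_1+\lambda$. There are disjoint rotation
invariant measurable sets $\Omega_1,\dots,\Omega_k\subset\cO$, permuted
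transitively by $\cG$, with the following property. For every $i$,
each of $\cR_{\rm ad}$ and $\cR_{\rm sc}$ contains a unit vector whose
norm outside $\Omega_i$ is at most $\delta$.

\begin{theorem}\label{main}
There are $\delta>0$ and $C$, depending only on $k$, $\gamma$, and
$C_0$, such that the following holds. Assume H1--H3 and
$\eta\le\delta$. Then the spectrum of $H_\cO$ begins with $k$
eigenvalues $E_1^\cO\le\dots\le E_k^\cO$, and
\[
\big|\,(E_j^\cO-E_1^\cO)-(a_j-a_1)\,\big|\ \le\ C\,\eta\,\Delta,
\qquad 1\le j\le k .
\]
More precisely, there are a real number $E_*$ and an isometry $\cV$
from $\cR_{\rm ad}$ onto the corresponding spectral subspace, such that
$\cV$ commutes with $\cG$ and, on $\cR_{\rm ad}$,
\begin{equation}\label{matrixbound}
\|\cV-1\|\le C\sqrt\eta,\qquad
\|\cV^*H_\cO\cV-E_*-\Had\|\ \le\ C\,\eta\,\Delta .
\end{equation}
\end{theorem}

For a symmetric double well, the localization in H3 is automatic.

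\begin{cor}\label{double}
Assume H1 and H2 with $r=0$, with $\cO$ connected, and with $\chi$
continuous on $\cO$. Suppose some element of $\cG$ reverses the sign of
the second eigenfunction $\phi_2$ of $\Hsc$. Take $k=2$ and
$\lambda=\min(e_3-e_1,\gamma)$. If $\Delta/\lambda$ and $\eta$ are
small enough, then
$|(E_2^\cO-E_1^\cO)/\Delta-1|\le C\eta$.
\end{cor}

\pf
The sets $\Omega_\pm=\{\pm\phi_2>0\}$ are permuted by $\cG$, because
$e_2$ is simple. The function $|\phi_2|$ has energy $e_2$ and is
orthogonal to $\phi_2$. Hence
$\|\,|\phi_2|-\phi\,\|^2\le2\Delta/\lambda$, and
$(\phi\pm\phi_2)/\sqrt2$ has norm at most $(\Delta/\lambda)^{1/2}$
outside $\Omega_\pm$. Also $a_j=e_j$ and $\Delta\le\lambda/L$. So H3
holds.\ep

\noindent{\bf Remarks}
\begin{enumerate}
\item No limit is taken in Theorem \ref{main}, so the masses may be
scaled at different rates. In \cite{HJ2}, hydrogen has mass of order
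$\epsilon^{-3}$ and the other nuclei have masses of order
$\epsilon^{-4}$. Suppose $e_1$ and $\lambda$ have the orders
$\epsilon^{3/2}$ and $\epsilon^{5/2}$ of the fastest and slowest
vibrations found there. If $r=0$ and $L=O(1/h)$, then
$\eta=O(\epsilon^{1/2})$.
\item By (\ref{matrixbound}), the operators $e^{-itH_\cO}$ and
$e^{-it(E_*+\Had)}$ differ on $\cR_{\rm ad}$ by at most
$C(\sqrt\eta+\eta\Delta|t|)$. The adiabatic dynamics is therefore
accurate over many tunneling times $1/\Delta$.
\end{enumerate}

\section{The Perturbation Expansion in the Non--Adiabatic Coupling}
\label{expansion}

In this section, constants depend only on $k$, $\gamma$, and $C_0$,
and $\delta$ is chosen last. In particular, $L\ge\log(1/\delta)$ is as
large as we wish.

\subsection{The Effective Matrix}

We regard $\Psi$ as the pair $(f,\Psi_\perp)$, and in this section
$D\Psi$ means $(Df,D\Psi_\perp)$. Define
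\[
\fs(\Psi',\Psi)=\int\langle D\Psi',D\Psi\rangle+(U-e_1)\langle\Psi',\Psi\rangle,
\qquad \fs(\Psi)=\fs(\Psi,\Psi),
\]
and use the same notation for scalar functions. With $v=\Psi/\phi$ and
$v'=\Psi'/\phi$, the ground state representation reads
\begin{equation}\label{gsr}
\fs(\Psi',\Psi)=\int\langle Dv',Dv\rangle\,\phi^2 .
\end{equation}
Let $Yf=-2Df\cdot D\chi-fD^2\chi$. By H1,
\begin{equation}\label{Y}
\|Yf\|\le C\,(h|Df|+h^2|f|)\qquad\mbox{pointwise.}
\end{equation}
For complex $z$, let $H(z)$ be the operator with form
\begin{align}
\fh_z(\Psi',\Psi)\ =\ \fs(\Psi',\Psi)
&+\int\langle\Psi'_\perp,(H_e-U)\Psi_\perp\rangle\nonumber\\
&+z\int\Big(\langle\Psi'_\perp,Yf\rangle+\langle Yf',\Psi_\perp\rangle\Big)
+z^2\int r\,\overline{f'}f .\label{hz}
\end{align}
Since $\langle\chi,D\chi\rangle=0$, an integration by parts in the
cross terms gives $H(1)=H_\cO-e_1$. Also
$H(0)=(\Had-e_1)\oplus H_\perp$. Here $H_\perp\ge\gamma$, because
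$\fs\ge0$ and $H_e-U\ge\gamma$ on $\chi^\perp$.

\begin{lemma}\label{proj}
There is $c_0>0$ such that, for $|z|^2\eta\le c_0$, the circle
$|E|=2\lambda/L$ and the half line $E\le-2\lambda/L$ lie in the
resolvent set of $H(z)$. The spectral projection $\Pi(z)$ for the
interior of the circle is analytic and has rank $k$. The range of
$\Pi_0=\Pi(0)$ is $\cR_{\rm ad}$, and
\[
\|\Pi(z)-\Pi_0\|\le C|z|\sqrt\eta,\qquad
\|H(z)\Pi(z)\|\le20\,\lambda/L .
\]
\end{lemma}

\pf
Put $\Lambda=H(0)+\lambda/L$. The spectrum of $H(0)$ lies in
$[0,\lambda/L]\cup[\lambda,\infty)$, so for the stated values of $E$,
\[
\|\Lambda^{1/2}(H(0)-E)^{-1}\Lambda^{1/2}\|\le5/2 .
\]
We have $\Had+\cE\le(2\cE L/\lambda)\Lambda$ on the first component,
and $\Lambda\ge\gamma$ on the second. By (\ref{Y}) and the definition
of $\beta$,
\[
\|\Lambda^{-1/2}(H(z)-H(0))\Lambda^{-1/2}\|\le C\,(|z|\sqrt\eta+|z|^2\eta).
\]
Choose $c_0$ so that this is at most $1/5$. The Neumann series gives
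$\|(H(z)-E)^{-1}\|\le5L/\lambda$, and shows that the resolvent differs
from its value at $z=0$ by at most $C|z|\sqrt\eta\,L/\lambda$.
Integration over the circle finishes the proof.\ep

After decreasing $c_0$, we can use the standard transformation
(see \cite{Ka})
\[
\cV(z)=\Pi(z)\Pi_0\,\big(\Pi_0\Pi(z)\Pi_0\big)^{-1/2}
\quad\mbox{on }\cR_{\rm ad},\qquad
\cV^\sharp(z)=\cV(\bar z)^* .
\]
Both are analytic. They satisfy $\cV^\sharp\cV=1$,
$\cV\cV^\sharp=\Pi(z)$, and $\|\cV(z)-1\|\le C|z|\sqrt\eta$. The
effective matrix and its traceless part are
\[
M(z)=\cV^\sharp(z)H(z)\cV(z),\qquad
M^\circ(z)=M(z)-k^{-1}\tr M(z).
\]
They commute with $\cG$. They are even in $z$, because the map
$(f,\Psi_\perp)\mapsto(f,-\Psi_\perp)$ conjugates $H(z)$ to $H(-z)$ and
is the identity on $\cR_{\rm ad}$.

\begin{prop}\label{disc}
There is $c_1\in(0,c_0]$ such that $\|M^\circ(z)\|\le C\Delta$ whenever
$|z|^2\eta\le c_1$.
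\end{prop}

\noindent{\bf Proof of Theorem \ref{main}}\quad
Write $M^\circ(z)=\sum_{n\ge0}M_nz^{2n}$. Proposition \ref{disc} and
Cauchy's estimates give
\begin{equation}\label{series}
\|M_n\|\ \le\ C\,\Delta\,(\eta/c_1)^n .
\end{equation}
For $\eta\le c_1/2$, it follows that
$\|M^\circ(1)-M^\circ(0)\|\le C\eta\Delta$. This is
(\ref{matrixbound}), with $\cV=\cV(1)$. By Lemma \ref{proj}, the
eigenvalues of $M(1)+e_1$ are the lowest $k$ points of the spectrum of
$H_\cO$. The min--max principle gives the estimate for their
differences.\ep

Thus the perturbation series for the tunneling matrix converges, and
by (\ref{series}) each further term gains a factor $C\eta$ in relative
accuracy. It remains to prove Proposition \ref{disc}.

\subsection{A Function that Separates One Well from the Others}

Fix $i$, and set $q=\Delta/\lambda=e^{-L}$ and $\delta_1=1/(8k^2)$.

\begin{lemma}\label{obstacle}
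There is a rotation invariant $C^1$ function $u:\cO\to[0,1]$ such that
\begin{equation}\label{ueq}
-D\cdot(\phi^2Du)=\sigma\,\phi^2,\qquad |\sigma|\le C\Delta,
\end{equation}
and such that the set $B=\{\,|u-1_{\Omega_i}|\le q\,\}$ has the
following property. For every invariant $w=(w_0,w_\perp)$ of class
$H^1_0$,
\begin{equation}\label{poinc}
\|1_{\cO\setminus B}\,w\|\ \le\ \delta_1\|w\|+(\fs(w)/\lambda)^{1/2}.
\end{equation}
\end{lemma}

\pf
Let $dm=\phi^2dx$, and let $\cD(u)=\int|Du|^2dm=\fs(u\phi)$ for real
invariant $u$ with $u\phi\in H_0^1$. The localized vectors of H3 form an
almost orthonormal basis of $\cR_{\rm sc}$. Expanding $\phi$ in this
basis, we see that $\phi1_{\Omega_j}$ is within $C\delta$ of a multiple
of the $j$th vector. By symmetry, its norm is $k^{-1/2}+O(\delta)$.
This has two consequences. First, every unit vector of $\cR_{\rm sc}$
is within $C\delta$ of a function that is bounded pointwise by $C\phi$.
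Second, if $g\phi$ is the projection of $\phi1_{\Omega_i}$ on
$\cR_{\rm sc}$, then
\begin{equation}\label{g}
\cD(g)\le\Delta,\qquad\|g-1_{\Omega_i}\|_{L^2(m)}\le C\delta .
\end{equation}

Let $\rho$ be the even convex function with $\rho(0)=0$ and
$\rho'(t)=\min(t/q,1)$ for $t\ge0$. For a large constant $\kappa$, we
minimize
\[
\frac12\,\cD(u)+\kappa\Delta\int\rho(u-1_{\Omega_i})\,dm .
\]
Truncating $u$ to $[0,1]$ increases neither term. By weak lower
semicontinuity, there is thus a minimizer with $0\le u\le1$. Its Euler
equation is (\ref{ueq}), with
$\sigma=\kappa\Delta\,\rho'(1_{\Omega_i}-u)$. By averaging over
rotations, the equation holds for all test functions, and elliptic
regularity gives $u\in C^1$. Comparison with $g$ gives
$\cD(u)\le\Delta+C\kappa\delta\Delta\le2\Delta$, if $\kappa\delta$ is
small.

Now test the equation with $2g-1$. The function $\sigma$ has the sign
of $2\cdot1_{\Omega_i}-1$, and $|\sigma|=\kappa\Delta$ outside $B$.
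Therefore
\[
\kappa\Delta\ m(\cO\setminus B)\ \le\ \int|\sigma|\,dm\ \le\
2\,\cD(u)^{1/2}\cD(g)^{1/2}+C\kappa\delta\Delta ,
\]
so $m(\cO\setminus B)\le3/\kappa+C\delta$. Take $\kappa$ large and then
$\delta$ small. By the first consequence above,
$\|1_{\cO\setminus B}\psi\|\le\delta_1\|\psi\|$ for all
$\psi\in\cR_{\rm sc}$.

For scalar $w$, the component orthogonal to $\cR_{\rm sc}$ has norm at
most $(\fs(w)/\lambda)^{1/2}$, and (\ref{poinc}) follows. For a pair
$w$, apply this to the invariant scalar function $\|w(x)\|$, and use
$|D\|w\|\,|\le\|Dw\|$.\ep

\subsection{The Weighted Estimate}

We define the weight
\[
\Theta=p^{1-\theta},\qquad p=(u+q)(1+q-u),\qquad\theta=640/L\le1/2 .
\]
Primes on $\Theta$ denote derivatives with respect to $u$. Since
$q\le p\le1$, we have $1\le p^{-\theta}\le e^{640}$. Direct
differentiation gives
\begin{equation}\label{theta}
|\Theta'|\le C,\qquad
-\Theta''\ge1+\theta\,\Theta'^2/\Theta,\qquad
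\Theta\le Cq\ \mbox{ on }B .
\end{equation}

\begin{lemma}\label{weighted}
If $c_1$ is small and $|z|^2\eta\le c_1$, every unit vector $\Psi$ in the
range of $\Pi(z)$ satisfies, with $v=\Psi/\phi$,
\[
\int|Du|^2\|\Psi\|^2+\int\Theta\,\|Dv\|^2\phi^2+\int\Theta\,\|\Psi_\perp\|^2
\ \le\ C\,\Delta .
\]
\end{lemma}

\pf
Let $w=(w_0,w_\perp)=\Theta^{1/2}\Psi$, and put
\[
I_1=\int\Theta\|Dv\|^2\phi^2,\qquad
I_2=\int|Du|^2\|\Psi\|^2,\qquad
I_3=\int|D\Theta^{1/2}|^2\|\Psi\|^2 .
\]
Suppose first that $\Psi$ is any $H^1$ pair with compact support.
Testing (\ref{ueq}) with $u\|v\|^2$ gives
$I_2\le C\Delta\|\Psi\|^2+2I_2^{1/2}\fs(\Psi)^{1/2}$. By density,
smooth functions of $u$ are therefore bounded multipliers on the form
domain. Testing (\ref{ueq}) with $\Theta'\|v\|^2$ and using (\ref{gsr})
gives
\[
\re\fs(\Theta\Psi,\Psi)\ =\ I_1+\frac12\int
\big(\sigma\Theta'-\Theta''|Du|^2\big)\|\Psi\|^2 .
\]
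This identity also extends by density.

Now let $\Psi$ be as in the lemma, and set $Q=\frac12I_1+\theta I_3$.
By (\ref{theta}),
\begin{equation}\label{lower}
\re\fs(\Theta\Psi,\Psi)\ \ge\ 2Q+\tfrac12I_2-C\Delta .
\end{equation}
By (\ref{gsr}), $\fs(w)\le2I_1+2I_3\le2Q/\theta$. By (\ref{poinc}),
$\|w\|^2\le8\|1_Bw\|^2+8\fs(w)/\lambda$. Since $\Theta\le Cq$ on $B$, we
obtain
\begin{equation}\label{mass}
\theta\lambda\,\|w\|^2\ \le\ 16\,Q+C\Delta .
\end{equation}

We turn to the other terms of $\fh_z(\Theta\Psi,\Psi)$. The second term
of (\ref{hz}) is at least $\gamma\|w_\perp\|^2$. By (\ref{Y}), we have
pointwise
\[
\|\Theta\,Yf\|+\|Y(\Theta f)\|\ \le\ Ch\,\Theta^{1/2}
\big(|Dw_0|+|D\Theta^{1/2}|\,|f|+h|w_0|\big).
\]
Moreover, $\int(|Dw_0|^2+U|w_0|^2)\le\fs(w)+e_1\|w\|^2$. So the
$z$--dependent terms are bounded in absolute value by
\[
\frac\gamma2\|w_\perp\|^2+C|z|^2(h^2+\beta)
\big(\fs(w)+I_3+\cE\|w\|^2\big)
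\ \le\ \frac\gamma2\|w_\perp\|^2+C|z|^2\eta\,(Q+\Delta).
\]
Here we used $\fs(w)+I_3\le3Q/\theta$ and (\ref{mass}). Choose $c_1$ so
that the last constant satisfies $Cc_1\le1$. Together with
(\ref{lower}), this gives
\begin{equation}\label{almost}
Q+\tfrac12I_2+\frac\gamma2\|w_\perp\|^2\ \le\
C\Delta+\re\langle\Theta\Psi,H(z)\Psi\rangle .
\end{equation}

Let $N$ be the norm of the multiplication operator $\Theta^{1/2}$,
restricted to the range of $\Pi(z)$. The vector $H(z)\Psi$ lies in this
range. By Lemma \ref{proj}, the last term of (\ref{almost}) is
therefore at most $20(\lambda/L)N^2$. Apply (\ref{mass}) and
(\ref{almost}) to a unit vector for which $\|w\|=N$. We find
\[
640\,(\lambda/L)\,N^2\ \le\ 320\,(\lambda/L)\,N^2+C\Delta .
\]
Hence the right side of (\ref{almost}) is at most $C\Delta$ for every
unit vector in the range of $\Pi(z)$.\ep

\subsection{The Bound on the Disc}

We now prove Proposition \ref{disc}. Let $G:[0,1]\to[0,1]$ be smooth,
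equal to $0$ on $[0,1/3]$, and equal to $1$ on $[2/3,1]$. Put
$g_i=G(u)$ and $\hat g_i=\cV^\sharp(z)\,g_i\cV(z)$. We first show that
\begin{equation}\label{comm}
\|\,[M(z),\hat g_i]\,\|\ \le\ C\Delta .
\end{equation}
For unit vectors $\xi,\xi'\in\cR_{\rm ad}$, let $\Psi=\cV(z)\xi$ and
$\Psi'=\cV(\bar z)\xi'$. Since $H(z)^*=H(\bar z)$,
\[
\langle\xi',[M(z),\hat g_i]\,\xi\rangle
=\fh_z(\Psi',g_i\Psi)-\fh_z(g_i\Psi',\Psi).
\]
The second and last terms of (\ref{hz}) cancel in this difference. We
use (\ref{gsr}) for the first term, and
$Y(g_if)-g_iYf=-2f\,Dg_i\cdot D\chi$ for the third. The difference is
then bounded by
\[
C\int|Dg_i|\Big(\big(\|Dv'\|\,\|v\|+\|v'\|\,\|Dv\|\big)\phi^2
+|z|h\big(\|\Psi'_\perp\|\,|f|+|f'|\,\|\Psi_\perp\|\big)\Big).
\]
We have $|Dg_i|\le C\,\Theta^{1/2}|Du|$, because $\Theta\ge1/9$ wherever
$Dg_i\ne0$. Also $|z|^2h^2\le|z|^2\eta\le1$. The Schwarz inequality and
Lemma \ref{weighted}, applied at $z$ and $\bar z$, now give
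(\ref{comm}).

Next, choose an orthonormal basis of $\cR_{\rm ad}$ within $C\delta$ of
the localized vectors in H3, and let $\pi_1,\dots,\pi_k$ be its rank
one projections. The operator $\omega_i=\Pi_01_{\Omega_i}\Pi_0$ is
within $C\delta$ of $\pi_i$. Since $g_i=1_{\Omega_i}$ on $B$, and
$\fs(\xi)\le\lambda/L$ for unit $\xi\in\cR_{\rm ad}$, the bound
(\ref{poinc}) shows that both $\omega_i$ and $\hat g_i$ are within
\[
\delta'\ =\ \delta_1+L^{-1/2}+C\delta+C\sqrt{c_1}
\]
of $\pi_i$. We may assume $\delta'\le1/(4k^2)$.

By (\ref{comm}), each off--diagonal entry of $M^\circ$ in this basis is
at most $C\Delta+2\delta'\|M^\circ\|$. The number
$\tr(M^\circ\omega_i)$ is independent of $i$, because $M^\circ$
commutes with $\cG$. It differs from the $i$th diagonal entry by at most
$k\delta'\|M^\circ\|$. Since $\tr M^\circ=0$, each diagonal entry is at
most $2k\delta'\|M^\circ\|$. Consequently,
\[
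\|M^\circ\|\ \le\ C\Delta+2k^2\delta'\|M^\circ\|\ \le\
C\Delta+\tfrac12\|M^\circ\| .
\]
This proves Proposition \ref{disc}, and with it Theorem \ref{main}.\ep

\section{The Unconfined Coulomb Molecule}\label{free}

We now take $M_\mu=m_\mu/h^2$ with fixed $m_\mu$, and let $h\to0$. We
give $X$ the norm $|x|^2=\sum m_\mu|x_\mu|^2$, so that
$D=h\nabla/\sqrt2$. The Born--Oppenheimer potential and operator are
\[
V(x)=\inf\sigma(H_e^0(x)),\qquad H_{\rm BO}=T+V\quad\mbox{on }L^2(X).
\]
Note that $H_e(x)\ge V(x)$. We choose the additive constant so that
$\inf V=0$.

\medskip\noindent{\bf C1.}\quad
We have $\liminf_{|x|\to\infty}V>0$. The zero set of $V$ consists of
$k\ge2$ rotation orbits $\cW_1,\dots,\cW_k$, permuted transitively by
$\cG$. On these wells, $V$ is a simple isolated eigenvalue, and its
Hessian is positive definite in the normal directions.

\medskip
Let $d$ be the distance for the Agmon length $\int\sqrt{2V}\,|dx|$. It
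is continuous, since $\sqrt V$ has only inverse square root
singularities. Put $d_i(x)=d(x,\cW_i)$ and
\[
\Sigma(x)=\min_{i\ne j}\,\big(d_i(x)+d_j(x)\big),\qquad
S=\min\Sigma>0,\qquad\cK=\{\Sigma=S\}.
\]
The compact set $\cK$ consists of the wells and the optimal tunneling
paths.

To handle the Coulomb singularities, we use Hunziker's distortion
\cite{Hu,KMSW}. Near any configuration without collisions, there are
diffeomorphisms of $\mathbb R^3$ that carry fixed reference points to
the nuclei. They are affine in $x$, and equal the identity outside a
compact set. After conjugation by the real unitary operators that they
induce on $\Hel$, the family $H_e^0(x)$ is analytic as a map from $H^2$
to $L^2$. The same is then true of $H_e(x)$, jointly in $(x,h^2)$. This
has two consequences.

First, consider a compact collision free set on which $V$ is a simple
isolated eigenvalue. The distorted eigenvector is analytic with values
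in $H^2$, so $\chi$ is $C^2$ with values in $L^2$. The bounds in H1
hold there uniformly for small $h$, and
\begin{equation}\label{W}
V_e+\|D\chi\|^2=V+h^2W_h,\qquad W_h\ge0\ \mbox{ bounded in }C^1 .
\end{equation}
Second, suppose $V(x_*)$ is an isolated eigenvalue of finite
multiplicity $n\ge2$. Near $x_*$, $V$ is then the lowest eigenvalue of
an analytic real symmetric $n\times n$ matrix $\cM(x)$, obtained by
restricting to the spectral subspace, with $\cM(x_*)=V(x_*)I$. We call
$x_*$ a \emph{conical intersection} if the matrices
$\partial_j\cM(x_*)$ have no common eigenvector. The usual double cones
have this property.

\medskip\noindent{\bf C2.}\quad
At each collision free point of $\cK$, either $V$ is a simple isolated
eigenvalue, or there is a conical intersection.

\medskip
Nothing is assumed about crossings away from $\cK$. Let $E_j$ and
$e_j^{\rm BO}$ be the lowest eigenvalues of $H$ and $H_{\rm BO}$, and
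let $\Delta_{\rm BO}=e_k^{\rm BO}-e_1^{\rm BO}$.

\begin{theorem}\label{coulomb}
Assume C1 and C2, and fix a sufficiently small $s_0>0$. Then
$\cO=\{\Sigma<S+s_0\}$ satisfies H1, and the following hold as $h\to0$,
for $1\le j\le k$.
\begin{enumerate}
\item[(a)] $h\log\Delta_{\rm BO}\to-S$.
\item[(b)] If $a_j$ are the eigenvalues of $\Had$ on $\cO$ with
$U=V_e+\|D\chi\|^2$, then
\[
E_j-E_1\ =\ a_j-a_1+O(h)\,\Delta_{\rm BO}.
\]
\item[(c)] If the real normalized electronic ground state can be chosen
continuously on $\cK$, then
\[
E_j-E_1\ =\ e_j^{\rm BO}-e_1^{\rm BO}+O(h^{1/2})\,\Delta_{\rm BO}.
\]
In particular, $(E_k-E_1)/\Delta_{\rm BO}\to1$ and
$h\log(E_k-E_1)\to-S$.
\end{enumerate}
\end{theorem}

\noindent{\bf Remark}\quad
In case (c), any leading order formula for the scalar width, such as
an instanton formula with its prefactor, holds for the molecule as
well.

\subsection{The Optimal Paths}

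\begin{prop}\label{paths}
Under C1, the set $\cK$ contains no nuclear collision and no conical
intersection.
\end{prop}

\pf
Let $x_*\in\cK$ lie outside the wells, with $d_i(x_*)+d_j(x_*)=S$. Take
almost minimizing curves from $x_*$ to $\cW_i$ and to $\cW_j$, and stop
them when they leave a small ball on which $V\ge c>0$. The
Arzel\`a--Ascoli theorem and Fatou's lemma give an arc through $x_*$
that minimizes the Agmon length between its endpoints. Parametrize it
so that $|\dot x|=\sqrt{2V}$ and $x(0)=x_*$. The action
$\int(\frac12|\dot x|^2+V)\,dt$ of any curve is at least its Agmon
length, with equality for this arc. So the arc minimizes the action on
$[-t_0,t_0]$ with fixed endpoints, for small $t_0$. Fix a smooth
$b:\mathbb R\to[0,1]$, supported in $(-t_0,t_0)$, with $b=1$ on
$[-t_0/2,t_0/2]$. Below, $\varepsilon>0$ is small.

\medskip\noindent{\it Collisions.}\quad
Suppose $x_\mu(0)=x_\nu(0)$. The potential $V$ is the sum of the
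nuclear repulsion and a Lipschitz function. Indeed, Hardy's inequality
gives
\[
\big|\,|y-x_\mu|^{-1}-|y-x'_\mu|^{-1}\big|\ \le\ 4\,|x_\mu-x_\mu'|\,(-\nabla_y^2),
\]
and low energy electron states have uniformly bounded kinetic energy.
Displace nucleus $\mu$ by $\varepsilon b(t)\,\mathbf n$, restore the
center of mass, and average the action over unit vectors $\mathbf n$.
The kinetic term rises by at most $C\varepsilon^2$, and the Lipschitz
term by at most $C\varepsilon$. By Newton's theorem, each repulsion
$1/|x_\mu-x_{\nu'}|$ is replaced by
$1/\max(|x_\mu-x_{\nu'}|,\varepsilon b)$, so none of them increases.
Where $b=1$ and $|x_\mu-x_\nu|\le\varepsilon/2$, the $\mu\nu$ term falls
by at least $Z_\mu Z_\nu/\varepsilon$. Since $\dot x\in L^2$, we have
$|x_\mu-x_\nu|=o(|t|^{1/2})$. The measure of this set of times, divided
by $\varepsilon^2$, therefore tends to infinity. So the averaged action
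decreases for small $\varepsilon$, which is a contradiction.

\medskip\noindent{\it Conical intersections.}\quad
Suppose $x_*$ is conical. The arc is then Lipschitz, so
$\|\cM(x)-V(x)\|\le C|t|$ at $x=x(t)$. Let $\tau$ be a real unit ground
state of $\cM(x)$, and let $\mathbf n_j$ be the coordinate directions
of $X$. Using $\tau$ as a trial vector, we see that
\[
\partial^2_{j,\varepsilon}V:=V(x+\varepsilon\mathbf n_j)+V(x-\varepsilon\mathbf n_j)-2V(x)
\ \le\ C\varepsilon^2\qquad\mbox{for every }j .
\]
If $t_0$ is small, compactness and the absence of common eigenvectors
give an index $j$ and a unit vector $\tau'\perp\tau$ with
$\langle\tau',\partial_j\cM(x)\tau\rangle\ge c$. Use
$\tau\mp\alpha\tau'$ as trial vectors at
$x\pm\varepsilon\mathbf n_j$. For this $j$, we obtain
\[
\partial^2_{j,\varepsilon}V\ \le\ C\varepsilon^2+
\frac{2\,(C\alpha^2|t|-2c\,\alpha\varepsilon)}{1+\alpha^2}.
\]
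For $|t|\ge\varepsilon$, the choice $\alpha=c\varepsilon/(C|t|)$ makes
the right side at most $C\varepsilon^2-c'\varepsilon^2/|t|$. Now add the
changes in action for all the curves
$x(t)\pm\varepsilon b(t)\mathbf n_j$. The terms linear in $\varepsilon$
cancel, and the sum is at most
$C\varepsilon^2-c'\varepsilon^2\log(t_0/2\varepsilon)$. This is negative
for small $\varepsilon$, again a contradiction.\ep

By C2, $V$ is now a simple isolated eigenvalue on $\cK$. By
compactness, this remains true on the closure of $\cO$ if $s_0\le S$ is
small, and that closure is collision free. Every point of $\cO$ is
joined to a well within $\cO$ by an almost minimizing curve. Hence
$\cG$ is transitive on the components of $\cO$, and H1 holds.

\subsection{Localization Near the Optimal Paths}\label{loc}

Let $\mathsf B$ be any of $H$, $H_\cO$, $H_{\rm BO}$, $\Hsc$, and $\Had$,
where $U=V+O(h^2)$ satisfies H2. Fix a small $s>0$, and let
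$\cT_i=\{d_i<s\}$. The stabilizer of a configuration in $SO(3)$ is
connected. So, by rotating a choice made on a normal slice, we obtain
a real rotation invariant choice of $\chi$ on $\cT_i$. Let $\psi_i$ be
the normalized Dirichlet ground state of $T+V$ on $\cT_i$, multiplied
by this $\chi$ unless $\mathsf B$ is scalar. We write
$\tilde O(e^{-a/h})$ for $O(e^{-(a-C's)/h})$, with $C'$ independent
of~$s$.

\begin{lemma}\label{decay}
There are $\omega,c_2>0$ such that the spectrum of $\mathsf B$ below
$(\omega+2c_2)h$ consists of $k$ eigenvalues $\omega h+o(h)$. Their
spectral projection $\Pi$ satisfies $\|\Pi\psi_j-\psi_j\|\to0$. If
$|E-\omega h|=c_2h$ and $\Psi=(\mathsf B-E)^{-1}\psi_j$, then
\begin{equation}\label{agmon}
\|e^{\min(d_j,2S)/h}\,\Psi\|=O(e^{C's/h}).
\end{equation}
The same bound holds for $D\Psi$ on compact subsets of $\cO$ that are
disjoint from the closures of the $\cT_i$.
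\end{lemma}

\pf
Apply the harmonic approximation \cite{Si1,HS} in the variables normal
to $\cW_i$. It shows that the first invariant Dirichlet eigenvalue of
$T+V$ on $\cT_i$ is $\omega h+o(h)$, and that the second exceeds
$(\omega+3c_2)h$. For $\Psi$ supported in $\cT_i$, (\ref{Y}) bounds the
form of $H$ from below by
\[
(1-Ch^2)\int\big(|Df|^2+V|f|^2\big)-Ch^2\|f\|^2+\frac\gamma2\|\Psi_\perp\|^2 .
\]
Away from the wells, $H\ge V\ge c$. A fixed invariant partition of
unity has IMS error $O(h^2)$. The first two assertions follow from the
min--max principle, with the $\psi_i$ as trial vectors. The other four
operators are handled in the same way.

Let $F(0)=0$. Let $F'=0$ beyond $2S$ and within $2s$ of each of the
numbers $d(\cW_i,\cW_j)$, and let $F'=1$ elsewhere. The function
$\Phi=(1-s)F(d_j)$ is bounded, is constant on each set $\{d_i<2s\}$, and
vanishes on $\{d_j<2s\}$. It satisfies
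$V-\frac12|\nabla\Phi|^2\ge sV$ and $\Phi\ge\min(d_j,2S)-C's$. By
Hardy's inequality, $e^{\Phi/h}$ preserves the form domain.

Take smooth invariant cutoffs $\zeta_i$, supported in $\{d_i<2s\}$ and
equal to $1$ on $\cT_i$. Take another, $\zeta_0$, that vanishes near the
wells and equals $1$ wherever $\min_id_i\ge s/2$. Put
$v=e^{\Phi/h}\Psi$. Pairing $(\mathsf B-E)\Psi=\psi_j$ with
$\zeta_0^2e^{2\Phi/h}\Psi$ gives
\[
\|D(\zeta_0v)\|^2+\int(sV-Ch)\|\zeta_0v\|^2\ \le\ \|\zeta_0v\|+Ch^2\|v\|^2 .
\]
Hence $\|D(\zeta_0v)\|+\|\zeta_0v\|\le C(1+h\|v\|)$. Near the wells,
\[
(\mathsf B-E)\,\zeta_iv=\delta_{ij}\psi_j+[T,\zeta_i]\,\zeta_0v ,
\]
and $\|(\mathsf B-E)^{-1}\|\le C/h$. So $\|\zeta_iv\|\le C/h+Ch\|v\|$.
Adding these estimates gives $\|v\|\le C/h$, and then
$\|D(\zeta_0v)\|\le C$.\ep

\begin{lemma}\label{cut}
The differences of the first $k$ eigenvalues of $H$ agree with those of
$H_\cO$ up to $O(e^{-(S+s_0/4)/h})$. The same holds for $H_{\rm BO}$ and
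its Dirichlet restriction to $\cO$. Furthermore,
\[
a_k-e_1=O(e^{-c/h}),\qquad h\log(e_k-e_1)\to-S .
\]
\end{lemma}

\pf
Let $\mathsf G_{ij}=\langle\psi_i,\Pi\psi_j\rangle$ and
$\mathsf F_{ij}=\langle\psi_i,\mathsf B\Pi\psi_j\rangle$. By symmetry,
$\mathsf G=\mathsf g+\mathsf G'$ and $\mathsf F=\mathsf f+\mathsf F'$,
where $\mathsf g=1+o(1)$ and $\mathsf f$ are scalars, and $\mathsf G'$
and $\mathsf F'$ have zero diagonals. Integrating (\ref{agmon}) over the
circle shows that $\mathsf G'$ and $\mathsf F'$ are
$\tilde O(e^{-S/h})$. The first $k$ eigenvalues of $\mathsf B$ are those
of
\begin{equation}\label{inter}
\mathsf G^{-1/2}\mathsf F\mathsf G^{-1/2}=\frac{\mathsf f}{\mathsf g}
+\frac1{\mathsf g}\Big(\mathsf F'-\frac{\mathsf f}{\mathsf g}\,\mathsf G'\Big)
+\tilde O(e^{-2S/h}).
\end{equation}
In particular, $e_k-e_1=\tilde O(e^{-S/h})$ for every small $s$.

Let $R$ and $R_\cO$ be the resolvents of $H$ and $H_\cO$, or of their
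Born--Oppenheimer analogues. Choose an invariant
$\zeta\in C_c^\infty(\cO)$ that equals $1$ near
$\{\Sigma\le S+s_0/2\}$. Then
\[
\langle\psi_i,(R(E)-R_\cO(E))\psi_j\rangle=
\langle R_\cO(\bar E)\psi_i,\,[T,\zeta]\,R(E)\psi_j\rangle .
\]
On the support of $\nabla\zeta$, we have $d_i+d_j\ge S+s_0/2$ for
$i\ne j$. We also have $d_i\ge s_0/4$ there, because
$\Sigma\le S+2d_i$. By Lemma \ref{decay}, confinement changes
$\mathsf G'$ and $\mathsf F'$ by $\tilde O(e^{-(S+s_0/2)/h})$, and
changes $\mathsf g$ and $\mathsf f$ by $\tilde O(e^{-s_0/2h})$. Insert
this in (\ref{inter}) and take $s$ small. The first two assertions
follow.

Let $e_\cT$ be the Dirichlet ground state energy of $T+U$ on $\cT_i$.
The min--max principle gives $a_k\le e_\cT$. Since $\phi$ lies in the
span of the $\Pi\psi_j$, (\ref{agmon}) with smaller $s$ shows that it is
exponentially small in $L^2$ outside any neighborhood of the wells.
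Cutting $\phi$ off inside $\cT_i$ gives $e_\cT\le e_1+O(e^{-c/h})$.

It remains to bound $\Delta=e_k-e_1$ from below. The function
$\ell_h=-h\log\phi$ satisfies
\[
\tfrac12|\nabla\ell_h|^2=U-e_1+\tfrac h2\nabla^2\ell_h .
\]
Interior estimates and Harnack's inequality on balls of radius $h$ show
that $\phi\le h^{-C}$ and $|\nabla\ell_h|\le C$ on compact subsets of
$\cO$. Since $\phi$ is invariant and has mass $1/k+o(1)$ near each well,
$\ell_h\to0$ on the wells. Testing the equation with non--negative
functions shows that every locally uniform limit $\ell$ satisfies
$|\nabla\ell|^2\le2V$ almost everywhere.

Join two wells $\cW_i$ and $\cW_j$ by a curve of Agmon length less than
$S+s$. It lies in $\cO$, and each of its points is within length
$(S+s)/2$ of one end. So there is a smooth connected neighborhood
$\mathcal N\Subset\cO$ of the curve and the two wells on which
$\phi^2\ge e^{-(S+2s)/h}$ for small $h$. Let
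$g\phi=\Pi(\phi1_{\cT_i})$. As in (\ref{g}), we have $\cD(g)\le\Delta$ and
$\|g-1_{\cT_i}\|_{L^2(m)}\to0$. Let $\bar g$ be the Lebesgue mean of $g$
over $\mathcal N$. Poincar\'e's inequality on $\mathcal N$ gives
\[
c\ \le\ \int_{\mathcal N}|g-\bar g|^2\phi^2\ \le\
h^{-C}\int_{\mathcal N}|\nabla g|^2\ \le\ h^{-C-3}\,e^{(S+2s)/h}\,\Delta .
\]
Since $s$ is arbitrary, the proof is complete.\ep

\subsection{Completion of the Proof}

We now prove Theorem \ref{coulomb}. Part (a) follows from Lemma
\ref{cut} with $U=V$. For any $U=V+O(h^2)$ that satisfies H2, Lemmas
\ref{decay} and \ref{cut} verify H3 for small $h$, with
$\Omega_i=\cT_i$ and $\lambda=c_2h$. They also give $\cE=O(h)$ and
$L=(S+o(1))/h$. Hence
\[
\eta\ \le\ C\,(h^2+\beta)/h .
\]
By (a), the errors $O(e^{-(S+s_0/4)/h})$ in Lemma \ref{cut} are
exponentially small compared with $\Delta_{\rm BO}$.

The function $W_h$ in (\ref{W}) is $\cG$--invariant, so it has a single
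value $W_h^0$ on the wells. Consider $U=V+h^2W_h^0$. Since the wells are
non--degenerate,
\[
|r|=h^2|W_h-W_h^0|\ \le\ Ch^2\sqrt V\ \le\ Ch^{3/2}(V+h).
\]
Thus $\beta=O(h^{3/2})$ and $\eta=O(h^{1/2})$. Under the hypothesis of
(c), the continuous choice of ground state extends from $\cK$ to $\cO$
if $s_0$ is small. Then $\Had=\Hsc$, and up to a constant this operator
is the Dirichlet restriction of $H_{\rm BO}$. Theorem \ref{main} and
Lemma \ref{cut} give (c).

For (b), take $U=V+h^2W_h$, so that $\beta=0$ and $\eta=O(h)$. Theorem
\ref{main} and Lemma \ref{cut} give the stated formula with error
$O(h)\Delta$, where $\Delta$ is the width for the scalar operator
$T+V+h^2W_h$ on $\cO$. Finally, apply Theorem \ref{main} once more, with
a one--dimensional electron space, $H_e=V+h^2W_h$, and $U=V+h^2W_h^0$.
Together with Lemma \ref{cut}, this shows that
$\Delta=(1+O(h^{1/2}))\,\Delta_{\rm BO}$, which proves (b).\ep

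\begin{thebibliography}{99}

\bibitem{BGK} A. Bovier, V. Gayrard, and M. Klein, Metastability in
reversible diffusion processes II: Precise asymptotics for small
eigenvalues. {\it J. Eur. Math. Soc.} {\bf 7}, 69--99 (2005).

\bibitem{DFP} B. Devyver, M. Fraas, and Y. Pinchover, Optimal Hardy
weight for second--order elliptic operator: An answer to a problem of
Agmon. {\it J. Funct. Anal.} {\bf 266}, 4422--4489 (2014).

\bibitem{HJ3} G. A. Hagedorn and A. Joye, A time--dependent
Born--Oppenheimer approximation with exponentially small error
estimates. {\it Commun. Math. Phys.} {\bf 223}, 583--626 (2001).

\bibitem{HJ1} G. A. Hagedorn and A. Joye, A mathematical theory for
vibrational levels associated with hydrogen bonds I: The symmetric
case. {\it Commun. Math. Phys.} {\bf 274}, 691--715 (2007).

\bibitem{HJ2} G. A. Hagedorn and A. Joye, A mathematical theory for
vibrational levels associated with hydrogen bonds II: The
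non--symmetric case. {\it Rev. Math. Phys.} {\bf 21}, 279--313 (2009).

\bibitem{HS} B. Helffer and J. Sj\"ostrand, Multiple wells in the
semi--classical limit I. {\it Commun. Partial Differential Equations}
{\bf 9}, 337--408 (1984).

\bibitem{Hu} W. Hunziker, Distortion analyticity and molecular
resonance curves. {\it Ann. Inst. H. Poincar\'e Phys. Th\'eor.}
{\bf 45}, 339--358 (1986).

\bibitem{Je} T. Jecko, On the mathematical treatment of the
Born--Oppenheimer approximation. {\it J. Math. Phys.} {\bf 55}, 053504
(2014).

\bibitem{Ka} T. Kato, {\it Perturbation Theory for Linear Operators},
second edition. Springer, 1976.

\bibitem{KMSW} M. Klein, A. Martinez, R. Seiler, and X. P. Wang, On the
Born--Oppenheimer expansion for polyatomic molecules. {\it Commun.
Math. Phys.} {\bf 143}, 607--639 (1992).

\bibitem{Mar} C. Marchal, How the method of minimization of action
avoids singularities. {\it Celestial Mech. Dynam. Astronom.} {\bf 83},
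325--353 (2002).

\bibitem{Ma} A. Martinez, D\'eveloppements asymptotiques et effet
tunnel dans l'approximation de Born--Oppenheimer. {\it Ann. Inst. H.
Poincar\'e Phys. Th\'eor.} {\bf 50}, 239--257 (1989).

\bibitem{MS} A. Martinez and V. Sordoni, Twisted pseudodifferential
calculus and application to the quantum evolution of molecules.
{\it Mem. Amer. Math. Soc.} {\bf 200}, no. 936 (2009).

\bibitem{MT} C. A. Mead and D. G. Truhlar, On the determination of
Born--Oppenheimer nuclear motion wave functions including complications
due to conical intersections and identical nuclei. {\it J. Chem. Phys.}
{\bf 70}, 2284--2296 (1979).

\bibitem{Sh} J. Shapiro, Instantons in a double--well are Poisson
distributed. arXiv:2608.23342 (2026).

\bibitem{Si1} B. Simon, Semiclassical analysis of low lying eigenvalues
I: Non--degenerate minima. {\it Ann. Inst. H. Poincar\'e Sect. A}
{\bf 38}, 295--308 (1983).

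\bibitem{Si2} B. Simon, Semiclassical analysis of low lying eigenvalues
II: Tunneling. {\it Ann. of Math.} {\bf 120}, 89--118 (1984).

\end{thebibliography}

\end{document}
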